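\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Lb}{\underline{L}}
\newcommand{\Db}{\underline{D}}
\newcommand{\Pb}{\underline{P}}
\newcommand{\Xb}{\underline{X}}
\newcommand{\hb}{\underline{h}}
\newcommand{\xib}{\underline{\xi}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\etab}{\underline{\eta}}
\newcommand{\omb}{\underline{\omega}}
\newcommand{\ab}{\underline{\alpha}}
\newcommand{\bb}{\underline{\beta}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\mathbf{e}}
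\newcommand{\rr}{\mathfrak{r}}
\newcommand{\nao}{\mathring{\nabla}}
\newcommand{\gao}{\mathring{\gamma}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Continuous Extensions inside Rotating Black Holes]{A Sharp Threshold for Continuous Extensions inside Rotating Black Holes:\\ Finite-Energy Stability and Generic $C^0$-Inextendibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study vacuum perturbations, without symmetry, of the Kerr data on a spacelike cylinder inside a rotating black hole. We prove that the whole Cauchy horizon persists as a null boundary when the perturbation is small in an unweighted Sobolev norm, with no rate of decay. If the local norms of the perturbation are summable along the cylinder, the metric extends continuously, as in the theorem of Dafermos--Luk. If they are only required to be $p$-summable, with $1<p\le2$, the maximal development of generic data has no continuous extension at all. In particular, the $C^0$ formulation of strong cosmic censorship holds for small finite-energy perturbations of these data.
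\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
This paper concerns solutions of the Einstein vacuum equations
\begin{equation}\label{EVE}
\mathrm{Ric}(g)=0
\end{equation}
in $3+1$ dimensions which start close to the interior of a rotating Kerr black hole.

The Kerr interior ends at a Cauchy horizon, across which the metric extends smoothly. Penrose's strong cosmic censorship conjecture predicts that this is exceptional. Its strongest version, the \emph{$C^0$ formulation}, asks that the maximal globally hyperbolic development of generic data have no extension with a continuous metric. The Schwarzschild spacetime has no such extension, by a theorem of Sbierski \cite{Sb1}.

Dafermos and Luk \cite{DL} considered data on a spacelike hypersurface inside the black hole which approach Kerr at an \emph{integrable} polynomial rate. They proved that a piece of the Cauchy horizon persists and that the metric extends continuously across it. Together with the stability of the exterior \cite{KS,Hin,Sze}, this disproves the $C^0$ formulation for asymptotically flat data with standard fall-off. Integrability is used both to reach the horizon and to cross it. This leaves two questions about radiation which has finite energy but is not integrable.
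\begin{itemize}
\item \underline{Question I}: Does the Cauchy horizon survive as a null boundary?
\item \underline{Question II}: If it does, can the metric still be extended continuously?
\end{itemize}

Both have been studied in spherical symmetry, for a charged or massive scalar field. Van de Moortel \cite{VdM} answered Question I positively for decay rates $v^{-s}$ with $s>\frac12$. Kehle and Van de Moortel \cite{KV} showed that the field can then be unbounded, and announced that this excludes a class of spherically symmetric continuous extensions. They list unrestricted $C^0$-inextendibility as open. To our knowledge, neither question has been answered for \eqref{EVE}.

We answer both for small data on an interior cylinder. The horizon always survives, and generically there is no continuous extension.

\subsection{New Ingredients}
\begin{enumerate}
\item We show that the null expansions are \emph{quadratic} in the local size of the data, up to exponentially small errors. Finite energy then controls the area of the spheres, although their shape may degenerate.

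\item The connection coefficients are no longer uniformly bounded. We assign a signature to each quantity and divide it by the corresponding powers of two weights built from the data. In these variables the nonlinear terms are small. Counting signatures in this way goes back to Klainerman--Rodnianski \cite{KR}. Our energy estimate pairs the Bianchi equations, commutes only with angular derivatives and avoids elliptic estimates, as in An \cite{An}; see also Holzegel \cite{Hol}. We let the top-order energy grow at a rate independent of the number of derivatives and then interpolate, as in Fournodavlos--Rodnianski--Speck \cite{FRS}.

\item We find an obstruction to continuous extensions at a \emph{null} boundary. It uses Sbierski's boundary charts, timelike homotopies and spacelike diameters \cite{Sb1,Sb2}. The new step is a topological argument showing that every boundary chart covers an open set of angles.

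\item We construct long, weak wave trains which solve the constraints exactly and stretch the spheres by any prescribed factor.
\end{enumerate}

\subsection{Other Related Results}
For rapidly decaying data, the perturbed Cauchy horizon is generically a weak null singularity, of the kind constructed by Luk \cite{Luk}. Its singular character has been established by Luk--Sbierski \cite{LS}, who exclude Lipschitz extensions, and by Gurriaran \cite{Gur}. The preprint \cite{OAI} excludes $C^0\cap W^{1,2}_{\rm loc}$ extensions for Baire-generic asymptotically flat data near Kerr. These results do not exclude merely continuous extensions. For linear waves with a cosmological constant, the effect of the topology on censorship is studied in \cite{DSR}, and Baire-generic blow-up of the amplitude is proved in \cite{Keh}.

\subsection{Heuristic Argument}
Near the Cauchy horizon we write the metric in double null form,
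\begin{equation}\label{metric}
g=-4\Om^2\,du\,dv+\gamma_{AB}(d\theta^A-b^Adu)(d\theta^B-b^Bdu),\qquad \Om\approx e^{-(u+v)}.
\end{equation}
Angular derivatives enter the equations with a factor $\Om$. To leading order, each angle therefore sees a collision of plane waves. Let $\hat\chi$ be the shear. The shape of the spheres changes at the rate $|\hat\chi|$. By the Raychaudhuri equation, their area changes only at the rate $|\hat\chi|^2$. So $\hat\chi\in L^2$ should preserve the horizon, while convergence of $\gamma$ should require $\hat\chi\in L^1$.

A wave train of amplitude $\kappa$ and length $Q/\kappa$ can stretch a sphere by the factor $e^{Q}$. Its $L^p$ norm is $Q^{1/p}\kappa^{1-1/p}$, which tends to zero with $\kappa$ exactly when $p>1$.

\subsection{Main Results}
Fix Kerr parameters $0<|a|<M$ and Boyer--Lindquist coordinates $(\tau,r,\vartheta,\varphi)$. Fix $r_0\in(r_-,r_+)$, and let $\D_\K$ be the data induced on the complete spacelike cylinder $\Sigma=\{r=r_0\}\cong\R\times\Sp$. For tensors on $\Sigma$ we set
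\begin{equation}\label{norm}
\|\psi\|_{s,p}=\Big(\sum_{n\in\mathbb Z}\|\psi\|^p_{H^s(\{|\tau-n|\le1\})}\Big)^{1/p},\qquad 1\le p\le2 .
\end{equation}
For $p=2$ this is equivalent to the usual unweighted $H^s$ norm.

Let $\mathscr U^p$ be the set of smooth solutions $\D=(\bar g,k)$ of the vacuum constraints such that
\[
\|\D-\D_\K\|_{s_0,2}<\ep_0,\qquad \|\D-\D_\K\|_{s,p}<\infty\quad\text{for all }s .
\]
We give it the topology of all the norms $\|\cdot\|_{s,p}$. It is an open subset of a closed subset of a separable Fr\'echet space, hence a Polish space. Below, $s_0$ is sufficiently large and $\ep_0=\ep_0(M,a,r_0)$ is sufficiently small.

\begin{theorem}[Finite-Energy Stability of the Cauchy Horizon]\label{thm1}
Let $\D\in\mathscr U^2$. Its maximal development has a Cauchy hypersurface whose entire future is
\[
\{(u,v)\in\R^2:\ t:=u+v\ge t_0\}\times\Sp ,
\]
with metric \eqref{metric}. If $\gao$ denotes the round metric, then
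\[
|\log\Om+t|\le \frac t{100},\qquad C^{-1}\le\frac{\det\gamma}{\det\gao}\le C,\qquad e^{-C\sqrt t}\,\gao\le\gamma\le e^{C\sqrt t}\,\gao .
\]
If $\D\in\mathscr U^1$, the metric extends continuously across each of the null boundaries $\{v=\infty\}$ and $\{u=\infty\}$.
\end{theorem}

A \emph{$C^0$-extension} of a spacetime is a smooth isometric embedding onto a proper subset of a connected manifold of the same dimension with a continuous Lorentzian metric.

\begin{theorem}[Generic $C^0$-Inextendibility]\label{thm2}
Let $1<p\le2$. For all $\D$ in a dense $G_\delta$ subset of $\mathscr U^p$, the maximal globally hyperbolic development of $\D$ has no $C^0$-extension.
\end{theorem}

\begin{remark}
No symmetry, field equation or coordinate condition is imposed on the extension. The last assertion of Theorem \ref{thm1} shows that the range $p>1$ is sharp. That assertion is a version of the theorem of \cite{DL}, where a global two-ended statement is also announced.
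\end{remark}

\begin{remark}
As in \cite{DL}, our data are posed inside the black hole. We need many more derivatives than \cite{DL}. We do not claim that our data arise from an asymptotically flat exterior. Indeed, the generic developments in Theorem \ref{thm2} are singular in the past as well as in the future.
\end{remark}

\section{Setting, Equations and Notations}

\subsection{Double Null Foliation}\label{sec:fol}
Until Section \ref{sec:final}, data are posed on a cylinder $\Sigma_{t_0}=\R_x\times\Sp$ labelled by a large number $t_0$. On it we set $u=(t_0-x)/2$ and $v=(t_0+x)/2$. We extend $u$ and $v$ as optical functions increasing to the future, and put
\[
t=u+v,\qquad x=v-u .
\]
We extend $\theta\in\Sp$ to be constant along the generators of the level sets of $u$. The metric then has the form \eqref{metric}. The null fields $L=\partial_v$ and $\Lb=\partial_u+b$ generate the \emph{outgoing} and \emph{ingoing} rays. We write $\Sigma_t$ for the level sets of $t$ and $S_{u,v}$ for the spheres.

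\subsection{Equations}
We set
\[
\chi=\tfrac12\mathcal L_L\gamma,\qquad \chib=\tfrac12\mathcal L_{\Lb}\gamma,\qquad \omega=L\log\Om,\qquad \omb=\Lb\log\Om .
\]
Let $\eta,\etab$ be the usual torsion forms of the null pair $(\Om^{-1}\Lb,\Om^{-1}L)$, so that $\eta+\etab=2\nabla\log\Om$. Let $\alpha,\beta,\rho,\sigma,\bb,\ab$ be \emph{$\Om^2$ times} the usual curvature components of this pair. We write $D,\Db$ for the covariant derivatives along $L,\Lb$, projected to the spheres, and $\nabla,K$ for the connection and Gauss curvature of $\gamma$.

The symbol $*$ denotes a combination of contractions with constant coefficients. In schematic terms, $\eta$ stands for either torsion and constant coefficients are omitted. The following equations are standard \cite[Chapter 1]{Chr}. Apart from the gauge equation for $b$, each has a \emph{conjugate}, obtained by exchanging $L$ and $\Lb$.

The null structure equations are
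\begin{gather}
D\chi=-\chi\cdot\chi+2\omega\chi-\alpha,\qquad D\eta=\chi*\eta-\Om^{-1}\beta,\qquad D\omb=-\rho+\Om^2\eta*\eta,\label{str1}\\
\begin{aligned}
\Db\tr\chi+\tr\chib\tr\chi&=2\Om^2(\dv\eta+|\eta|^2-K),\\
\Db\hat\chi+\tfrac12\tr\chib\,\hat\chi+\tfrac12\tr\chi\,\hat\chib&=\Om^2(\nabla\widehat\otimes\eta+\eta\widehat\otimes\eta),
\end{aligned}\label{str2}\\
\beta=\Om(\nabla\chi+\eta*\chi),\qquad \rho=-\Om^2K+\chi*\chib,\qquad \sigma=\Om^2\curl\eta+\chi*\chib,\label{str3}
\end{gather}
together with $\partial_vb=2\Om^2(\etab-\eta)^\sharp$. The Bianchi equations are
\begin{equation}\label{bianchi}
\begin{aligned}
\Db\alpha+\tfrac12\tr\chib\,\alpha&=\Om\nabla\widehat\otimes\beta+\chi*(\rho,\sigma)+\Om\eta*\beta,\\
D\beta&=\Om\dv\alpha+(\chi,\omega)*\beta+\Om\eta*\alpha,\\
\Db\beta&=\Om(\nabla\rho+{}^*\nabla\sigma)+(\chib,\omb)*\beta+\chi*\bb+\Om\eta*(\rho,\sigma),\\
D(\rho,\sigma)&=\Om(\dv\beta,-\dv{}^*\beta)+(\chi,\omega)*(\rho,\sigma)+\chib*\alpha+\Om\eta*\beta .
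\end{aligned}
\end{equation}

\subsection{Frames}
Since $\gamma$ may degenerate, we measure tensors in a moving frame. Let $\e\in\mathrm{End}(T\Sp)$ be an orientation preserving isometry from $\gao$ to $\gamma$ which is parallel along $L$. Through $\e$ we regard tensors on $S_{u,v}$ as tensors on the round sphere. This preserves pointwise norms. The shift $b$ is kept as a coordinate vector field.

Let $\nao$ be the round connection and $\mathsf J$ the infinitesimal rotation. There are a function $\varpi$ and a one-form $G$ such that
\[
D=\partial_v,\qquad \Db=\partial_u+\nao_b+\varpi\mathsf J,\qquad \Om\nabla=E\nao+G\mathsf J,\qquad E:=\Om\e .
\]
The quantities $\Om^{-1}G$ and $K$ are polynomials in $1/\det\e$ and in the angular derivatives of $\e$ of order at most one and two, respectively.

The one-form with components $(0,\varpi,\Om^{-1}G)$ in the frame $(L,\Lb,\e)$ is the difference of two connections. Its exterior derivative is the difference of their curvatures. Contract this identity with $L$. The round curvature drops out, and the other is given by the Gauss equation. With $\partial_v\e=-\chi\e$ we obtain
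\begin{equation}\label{frame}
\begin{aligned}
\partial_vE&=(\omega-\chi)E,&\partial_vG&=(\chi,\omega)*G+\beta+\chi*\Om\eta,\\
\partial_vb&=E*\Om\eta,&\partial_v\varpi&=\sigma+\Om\eta*(\Om\eta,G).
\end{aligned}
\end{equation}

\subsection{The Kerr Background}
Let $\iota$ be the Kerr isometry $(\tau,\varphi)\mapsto(-\tau,-\varphi)$. The local Killing fields of Kerr are spanned by $\partial_\tau$ and $\partial_\varphi$, and $\iota$ reverses all of them.

\begin{lemma}\label{lem:kerr}
Near $r=r_-$, the Kerr interior has an axisymmetric double null foliation and frame, defined for large $t$ and all $x$. The field $\partial_x$ is Killing, and $\iota$ exchanges $u$ and $v$. In every $C^k(\Sp)$,
\[
\log\Om+t,\ \e^{\pm1},\ \eta,\ \etab=O(1),\qquad \chi,\ \chib,\ \omega+1,\ \omb+1,\ b,\ \varpi,\ \alpha,\ \ab=O(e^{-2t}).
\]
\end{lemma}

\begin{proof}
In the analytic extension, $\{r=r_-\}$ is a bifurcate Killing horizon. On its two branches choose axisymmetric affine parameters $U,V$ which vanish on the bifurcation sphere and are exchanged by $\iota$. Extend them as optical functions. Transport $\theta$ and an axisymmetric frame $\e$ from the bifurcation sphere, first along $\{V=0\}$ and then along the outgoing rays.

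The horizon Killing field acts by boosts of $(U,V)$ and fixes $\theta$. Its flow extends the construction to all $U,V\le0$ with $z=UV$ small. Boost invariant smooth quantities are smooth functions of $(z,\theta)$. The shift, and the derivative of $\e$ along the ingoing rays, vanish on $\{V=0\}$. Now set $U=-e^{-2u}$ and $V=-e^{-2v}$. Then $z=e^{-2t}$, the function $\Om^2/z$ is smooth and positive in $(z,\theta)$, and $\partial_uz=\partial_vz=-2z$. The bounds follow, using \eqref{str1} for $\alpha$ and $\ab$.
\end{proof}

We mark these Kerr quantities by the subscript $\K$ and write $\check\psi=\psi-\psi_\K$. For perturbed data we take $\e=(\gamma^{-1}\gamma_\K)^{1/2}\e_\K$ on $\Sigma_{t_0}$.

\subsection{Definition of Signatures}
We assign pairs $(s,\underline s)$ according to the following table. Conjugation exchanges the two entries.
\[
\begin{array}{|c|c|c|c|c|c|}\hline
D,\ \chi,\ \omega&\Db,\ \chib,\ \omb,\ \varpi,\ b&\Om\nabla,\ E,\ G,\ \Om\eta,\ \Om\etab&\alpha&\beta&\rho,\ \sigma\\ \hline
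(1,0)&(0,1)&(\frac12,\frac12)&(2,0)&(\frac32,\frac12)&(1,1)\\ \hline
\end{array}
\]
Signatures add under products. By inspection, all terms of each equation in \eqref{str1}, \eqref{bianchi} and \eqref{frame} have the same signature, once the equation for $\eta$ is written for $\Om\eta$.

\subsection{Norms}
Let
\[
Y=(\log\Om,\e,b,\varpi,\chi,\chib,\omega,\omb,\eta,\etab,\alpha,\ab).
\]
On $\Sigma_{t_0}$, $Y$ is a smooth function of the $2$-jet of the data. For $\alpha$ this follows from \eqref{str1} and \eqref{str2}, because $L-\Lb$ is tangent to $\Sigma_{t_0}$.

In estimates, $|\psi|$ denotes the supremum over $S_{u,v}$. The norms $C^k$ and $H^k$ on the spheres refer to $\gao$. For a closed interval $I\subset\R$ we define the \emph{envelope} of the data,
\[
A(x)=\sup_{x'\in I}e^{-\delta|x-x'|}\,\|\check Y(t_0,x')\|_{H^{N+2}},\qquad x\in I .
\]
It satisfies $|A'|\le\delta A$. The domain of dependence of $I$ is
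\[
\Delta(I)=\{t\ge t_0,\ x\pm(t-t_0)\in I\}.
\]
There we write $A=A(x)$ and $A_\pm=A(x\pm(t-t_0))$. Note that $A_+$ depends only on $v$, and $A_-$ only on $u$. In the past of a sphere at time $t$, all values of $A$ and $A_\pm$ agree up to a factor $e^{2\delta t}$.

We fix constants in this order: a small absolute $\lambda<1/100$, then $\delta\ll\lambda$, then $N\gg1/\delta$, and finally a large $t_*$. The symbol $\ls$ allows constants depending on $M,a,\lambda,\delta,N$, but not on $t_0$, $I$ or the data. The letter $C_0$ denotes constants which are also \emph{independent of $\delta$ and $N$}. We write $\psi=O_*(A)$ if $|\psi|\ls Ae^{C_0\delta t}$.

\section{The Preliminary Estimates}

\subsection{The Bootstrap Argument}
Let $h,\hb$ be the traces of $\check\chi,\check\chib$, and let $\xi,\xib$ be their traceless parts. Integrals in $v$ are taken at fixed $u$, and conversely.

\begin{proposition}\label{prop:main}
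Let $t_0\ge t_*$ and $\ep=e^{-t_0}$, and suppose that
\begin{equation}\label{small}
\|A\|_{L^2(I)}+\|A\|_{L^\infty(I)}\le\ep .
\end{equation}
Then the solution exists in double null gauge and is smooth on $\Delta(I)$. It satisfies
\begin{equation}\label{BA}
|\log\Om+t|\le\lambda t,\qquad \|\check Y\|_{C^3}\le Ae^{\lambda t},\qquad \int|h|\,dv+\int|\hb|\,du\le1,
\end{equation}
and all the estimates of Section \ref{sec:ricci}.
\end{proposition}

For the proof we may take $I$ compact and $A>0$. The bounds \eqref{BA} hold strictly near $\Sigma_{t_0}$. We assume them on $\Delta(I)\cap\{t<T^*\}$ and improve them. The proof is completed in Section \ref{sec:close}.

\subsection{Equations for the Differences}
Since $\partial_v\log\det\e=-\tr\chi$, we have $\det\e\approx1$. Let $\mathcal P$ be a polynomial of bounded degree in $1/\det\e$ and $\nao^{\le3}Y$, in which $\log\Om$ occurs only differentiated. As $\lambda$ is small, \eqref{BA} gives
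\begin{equation}\label{rem}
|\Om^i\mathcal P|\ls e^{-it/2},\qquad |\Om^i\mathcal P-\Om_\K^i\mathcal P_\K|\ls e^{-it/2}\min(A_+,A_-),\qquad i=1,2 .
\end{equation}
We write $\rr$ for any term with $|\rr|\ls e^{-t}\min(A_+,A_-)$.

Eliminate $\beta,\rho,\sigma$ by \eqref{str3} and subtract the Kerr equations. By Lemma \ref{lem:kerr}, each cross term between a Kerr quantity and a difference has a factor $O(e^{-2t})$. So do the terms in which $\Db-\Db_\K$ acts on $\chi_\K$, $\omega_\K$ or $\alpha_\K$. Hence
\begin{gather}
\Db h+\hb h=\rr,\qquad \Db\xi+\tfrac12\hb\xi+\tfrac12h\xib=\rr,\label{diff1}\\
\Db\check\omega=\check\chi*\check\chib+\rr,\qquad \Db\check\alpha+\tfrac12\hb\check\alpha=\check\chi*\check\chi*\check\chib+\rr,\qquad D\check\varpi=\check\chi*\check\chib+\rr .\label{diff2}
\end{gather}
The conjugates of the first four equations hold as well. Each estimate for $\chi$, $\omega$ or $\alpha$ below is understood to include its conjugate.

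\section{Estimates for Ricci Coefficients}\label{sec:ricci}

We begin with the expansions. The division at a logarithmic time in the next proof goes back to Dafermos \cite{Daf}; see also \cite{VdM}.

\begin{proposition}\label{prop:h}
Under \eqref{small} and \eqref{BA}, we have $|h|\ls A_+$ and $|h|\ls e^{-t/2}+A_+^2$.
\end{proposition}

\begin{proof}
The first bound follows by integrating \eqref{diff1} along ingoing rays, since $\int|\hb|\,du\le1$. It implies the second in the \emph{early region} $\{A_+\le e^{-t/2}\}$.

Since $\delta$ is small, a past directed ray of either family which starts in the early region stays there. In this region $|h\xib|\ls A_+^2e^{2\lambda t}\ls A_+e^{-t/4}$, so \eqref{diff1} gives $|\xi|\ls A_+$. By \eqref{BA}, we also have $2\omega-\frac12\tr\chi=-2+O(e^{-t/4})$ there.

Fix $v$. The early region ends at $t_1=2\log(1/A_+)$, and $t_1\ge2t_0$ by \eqref{small}. Integrate the Raychaudhuri equation
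\[
D\tr\chi=(2\omega-\tfrac12\tr\chi)\tr\chi-|\hat\chi|^2
\]
along the outgoing rays which reach this value of $v$ at time $t_1$. We get
\[
|\tr\chi|(t_1)\ls e^{-2(t_1-t_0)}+\int_{t_0}^{t_1}e^{-2(t_1-t')}\big(e^{-4t'}+A_+^2e^{4\delta(t_1-t')}\big)\,dt'\ls A_+^2 .
\]
For $t\ge t_1$, integrate \eqref{diff1} from $t_1$. This gives $|h|\ls A_+^2+e^{-t_1}\ls A_+^2$.
\end{proof}

It follows that $\int|h|\,dv\ls\ep^{1/2}$, which improves the third bound in \eqref{BA}. Inserting Proposition \ref{prop:h} into \eqref{diff1}, we obtain for $u'\le u$
\begin{equation}\label{shear}
|\xi|(u,v)\ls|\xi|(u',v)+A_+e^{-(u'+v)/4}+A_+^2\int_{u'}^u|\xib|(u'',v)\,du'' .
\end{equation}

Set
\[
J=\min\big(\ep\sqrt t,\|A\|_{L^1(I)}\big),\qquad \nu_\pm=A_\pm(1+J),\qquad \mu_\pm=\nu_\pm+\nu_\pm^2 .
\]
On an interval of length at most $t$, with $J=J(t)$ held fixed, we have
\begin{equation}\label{intmu}
\int A_+\,dv\ls J,\qquad \int\mu_+\,dv\ls J(1+J)+\ep^2(1+J)^2\ls\ep t .
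\end{equation}

\begin{proposition}\label{prop:ricci}
Under \eqref{small} and \eqref{BA}, we have up to time $t$
\[
\int|\check\chi|\,dv\ls J,\qquad |\check\chi|\ls A_+(1+\nu_+),\qquad |\check\omega|\ls\mu_+,\qquad |\check\varpi|\ls\mu_-,\qquad |\check\alpha|\ls A_+(1+\nu_+)^3 .
\]
\end{proposition}

\begin{proof}
Let $X$ and $\Xb$ be the suprema of $\int|\xi|\,dv$ and $\int|\xib|\,du$ up to time $t$. Starting from $\Sigma_{t_0}$, \eqref{shear} gives $|\xi|\ls A_++A_+^2\Xb$. Hence $X\ls J+\ep^2\Xb$, and likewise $\Xb\ls J+\ep^2X$. So $X+\Xb\ls J$. With $|h|\ls A_+$, this proves the first two bounds. Integrating \eqref{diff2} now gives
\[
|\check\omega|\ls A_++A_+(1+\nu_+)J,\qquad |\check\alpha|\ls A_++A_+^2(1+\nu_+)^2J ,
\]
and the conjugate of the first bound for $\check\varpi$.
\end{proof}

\begin{proposition}\label{prop:metric}
Under \eqref{small} and \eqref{BA}, we have
\[
|\log\Om-\log\Om_\K|\ls\ep t,\qquad |\e^{\pm1}|\ls e^{CJ},\qquad \|\partial_vb\|_{C^1}\ls e^{-t},\qquad \|b\|_{C^1}\ls\ep .
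\]
Every component of $\check Y$ other than $\check\eta,\check\etab$ is $O_*(A)$.
\end{proposition}

\begin{proof}
Integrate $\partial_v\log\Om=\omega$, $\partial_v\e=-\chi\e$ and the equation for $b$, using Proposition \ref{prop:ricci}, \eqref{intmu}, \eqref{rem} and $\det\e\approx1$. For the last statement, note that $\mu_\pm\ls tA_\pm$ and $e^{CJ}\ls e^{\delta t}$. Then integrate the same equations for the differences, for instance $\partial_v\check\e=-\check\chi\e-\chi_\K\check\e$.
\end{proof}

For large $t_*$ this improves the first bound in \eqref{BA}.

\section{Energy Estimate}

\subsection{The Top-Order Estimate}

\begin{proposition}\label{prop:energy}
Under \eqref{small} and \eqref{BA}, we have $\|\check Y\|_{H^{N-1}}\ls Ae^{C_0t}$.
\end{proposition}

\begin{proof}
\emph{Step 1: The symmetric system.} Let
\[
U_+=(\alpha/\sqrt2,\beta,\rho,\sigma,\bb;\ \chib,\Om\etab,\omega),\qquad U_-=(\beta,\rho,\sigma,\bb,\ab/\sqrt2;\ \chi,\Om\eta,\omb,G,\varpi,E,b).
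\]
Equations \eqref{str1}, \eqref{bianchi}, their conjugates and \eqref{frame} take the form
\begin{equation}\label{system}
\begin{aligned}
(\partial_u+\nao_b)U_++\mathsf B^A(E\nao)_AU_-&=\mathsf Q_+(U,U),\\
\partial_vU_-+(\mathsf B^A)^{T}(E\nao)_AU_+&=\mathsf Q_-(U,U).
\end{aligned}
\end{equation}
The coefficients of $\mathsf B$ and of the quadratic maps $\mathsf Q_\pm$ are constant and $\nao$-parallel. The map $\mathsf B$ couples only curvature components. The shift does not occur in $\mathsf Q_\pm$. The components of $\mathsf Q_-$ in the equations for $E$ and $b$ have a factor $E$.

\emph{Step 2: Normalization.} Fix a sphere at time $T$, and let $A_0$ be the value of $A$ there. We work in its past, a triangle in the $(u,v)$-plane. With $J=J(T)$, set
\[
P(v)=1+\ep^{-1/2}\mu_+,\qquad \Pb(u)=1+\ep^{-1/2}\mu_- .
\]
By \eqref{intmu}, we have $1\le P\ls T$, $|P'|\le P$ and $\int P\,dv\le2T$ on the triangle. The same holds for $\Pb$.

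Divide each quantity of signature $(s,\underline s)$ by $P^s\Pb^{\underline s}$. Since signatures are conserved, \eqref{system} keeps its form, with $\Pb^{-1}\partial_u$ and $P^{-1}\partial_v$ in place of $\partial_u$ and $\partial_v$. The only new terms are diagonal, and their coefficients are bounded and independent of $\theta$.

Let $V_\pm$ be the normalized differences $\check U_\pm$, with the components $\check E$ and $\check b$ further multiplied by $e^{2\lambda t}$. By Proposition \ref{prop:ricci}, \eqref{str3} and \eqref{rem},
\begin{equation}\label{Vsmall}
|V|\ls\ep^{1/2}\quad\text{for all components other than that of }b .
\end{equation}
By \eqref{BA}, \eqref{str3}, \eqref{rem} and Proposition \ref{prop:metric},
\begin{equation}\label{VC1}
\|E\|_{C^1}+\|b\|_{C^1}\ls\ep^{1/2},\qquad \|V'\|_{C^1}\ls\ep e^{2\lambda t},
\end{equation}
where $V'$ consists of the components other than those of $E$ and $b$.

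\emph{Step 3: The differential inequality.} Subtract the Kerr equations, apply $\nao^i$ with $i\le N$, pair with $\nao^iV$ and integrate over the round sphere. There are four kinds of terms.

First, there are the terms with coefficients independent of $\theta$. They come from the weights and from the limiting value $-1$ of $\omega_\K$ and $\omb_\K$. They contribute at most $C_0\|V\|_{H^N}^2$.

Second, there are the other terms containing a Kerr quantity. Their coefficients are $O(e^{-t/2})$ in $C^{N+1}$. This includes $e^{2\lambda t}E_\K$ in the equations for $E$ and $b$.

Third, there are the quadratic terms from $\mathsf Q_\pm$. By Moser's product inequality and \eqref{Vsmall}, their $H^N$ norm is $\ls\ep^{1/2}\|V\|_{H^N}$.

Fourth, there are the angular principal terms. By the symmetry of \eqref{system}, they cancel after an integration by parts, up to commutators and first derivatives of $E$ and $b$. Let $V''$ be the components of $E$ and $b$. By Moser's commutator inequality and \eqref{VC1}, what remains is
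\[
\ls\ep^{1/2}\|V\|^2_{H^N}+e^{-2\lambda t}\|V''\|_{H^N}\|V'\|_{C^1}\|V\|_{H^N}\ls\ep^{1/2}\|V\|^2_{H^N}.
\]

Thus every constant depending on $N$ comes with a factor $\ep^{1/2}$. For large $t_*$ we get
\begin{equation}\label{energy}
\Pb^{-1}\partial_u\|V_+\|_{H^N}^2+P^{-1}\partial_v\|V_-\|_{H^N}^2\le C_0\|V\|_{H^N}^2 .
\end{equation}
The first equation of \eqref{system} alone gives in the same way
\begin{equation}\label{energy2}
\Pb^{-1}\partial_u\|V_+\|_{H^{N-1}}^2\le C_0\big(\|V_+\|_{H^{N-1}}^2+\|V_-\|_{H^N}^2\big).
\end{equation}
The second gives the analogous inequality for $V_-$.

\emph{Step 4: Integration.} Let $w=\exp\big(-C_0\int^vP-C_0\int^u\Pb\big)$. Then \eqref{energy} says
\[
\partial_u\big(wP\|V_+\|_{H^N}^2\big)+\partial_v\big(w\Pb\|V_-\|_{H^N}^2\big)\le0 .
\]
On the base of the triangle, $\|V\|_{H^N}\ls A_0e^{T}$. So on every null segment in the triangle
\[
\int P\|V_+\|_{H^N}^2\,dv+\int\Pb\|V_-\|_{H^N}^2\,du\ls A_0^2e^{C_0T}.
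\]
Gr\"onwall's inequality in \eqref{energy2} and its analogue now gives $\|V\|_{H^{N-1}}\ls A_0e^{C_0T}$.

Removing the normalization costs a power of $T$. Integrating $\check\omega$ bounds $\log\Om-\log\Om_\K$ in $H^{N-1}$. Finally, $\e$, $\eta$ and $\etab$ are $\Om^{-1}$ times components of $U$. We estimate them by Moser's inequalities and $|\log\Om-\log\Om_\K|\ls\ep t$. This costs a factor $\ls e^{C_0T}$.
\end{proof}

\subsection{Closing the Bootstrap}\label{sec:close}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Interpolation gives
\[
\|\psi\|_{C^3}\ls|\psi|^{1-\frac5{N-1}}\|\psi\|_{H^{N-1}}^{\frac5{N-1}} .
\]
Choose $N$ so that $5C_0/(N-1)\le\delta$, with $C_0$ from Proposition \ref{prop:energy}. By Proposition \ref{prop:metric}, all components of $\check Y$ other than the torsions are then $O_*(A)$ in $C^3$.

By \eqref{str1}, \eqref{str3} and $\etab=2\nabla\log\Om-\eta$, we now have $\partial_v\check\eta=\chi*\check\eta+O_*(A)$, where only $\check\eta$ itself occurs on the right. Since $\int|\chi|\,dv\ls1+J$, both $\check\eta$ and $\check\etab$ are $O_*(A)$. Interpolating again, we find $\|\check Y\|_{C^3}\ls Ae^{C_0\delta t}$. If $C_0\delta\le\lambda/2$ and $t_*$ is large, this improves the second bound in \eqref{BA}.

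It remains to continue the solution. Steps 3 and 4 above apply with any larger $N$, now with constants depending on $N$ and the data. So all angular derivatives of $U$ stay bounded up to $T^*$. Next, $\partial_x^iU$ solves a linear system with the principal part of \eqref{system}. Its coefficients and sources involve only angular derivatives of $\partial_x^{i'}U$ with $i'<i$. By induction, the same estimate bounds all derivatives in $x$ and $\theta$. The equations then bound the derivatives in $t$.

Thus the metric is smooth and nondegenerate up to $t=T^*$. Local existence extends the solution beyond $T^*$, and the null hypersurfaces issuing from the spheres extend the gauge. The improved bounds persist for a short time. Hence the bootstrap region is all of $\Delta(I)$.
\end{proof}

From now on $t_0\ge t_*$ is fixed, and so large that $\Sigma_{t_0}$ lies to the future of $\Sigma$ in Kerr. We define the norms \eqref{norm} on $\Sigma_{t_0}$ with $x$ in place of $\tau$. By the Sobolev and Young inequalities,
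\[
\|A\|_{L^p}+\|A\|_{L^\infty}\le C(t_0)\|\D-\D_\K\|_{N+6,p}
\]
for small data. Let $\mathscr V^p$ be the analogue of $\mathscr U^p$ on $\Sigma_{t_0}$, with $\|\D-\D_\K\|_{N+6,2}$ so small that \eqref{small} holds for $I=\R$. It is invariant under $\iota$.

\begin{corollary}\label{cor:global}
Theorem \ref{thm1} holds with $\mathscr V^p$ in place of $\mathscr U^p$.
\end{corollary}

\begin{proof}
The bounds are contained in \eqref{BA} and Proposition \ref{prop:metric}, together with $\det\e\approx1$.

Causal curves satisfy $|dx/dt|\le1$. So $\Delta(\R)$ is a development of the data, and $t\to\infty$ along each of its future inextendible timelike curves. Along such a curve $u$ or $v$ is unbounded, so its causal past meets $\Sigma_{t_0}$ in an unbounded set. It therefore has no endpoint in any globally hyperbolic development. Hence $\Delta(\R)$ is the entire future of $\Sigma_{t_0}$.

If $p=1$, then $J$ is bounded. By Proposition \ref{prop:ricci}, $|\chi|+|\omega+1|\le C(e^{-2t}+A_+)$, which is integrable in $v$. So $\e^{\pm1}$, $b$ and $\log\Om+t$ converge as $v\to\infty$, locally uniformly in $(u,\theta)$. In the coordinates $(u,-e^{-2v},\theta)$ the metric thus has a continuous nondegenerate limit, and we extend it constantly in the second coordinate. The other boundary is treated by applying $\iota$.
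\end{proof}

\section{An Obstruction to Continuous Extensions}

Let $\M$ be the maximal development of $\D\in\mathscr V^2$. In a $C^0$-extension, a \emph{future boundary point} is a point of $\partial\M$ which is the endpoint of a timelike curve that otherwise lies in $\M$ and is future directed there. Every $C^0$-extension has a future or a past boundary point \cite[Lemma 2.17]{Sb1}. We use the following result.

\begin{proposition}[Sbierski {\cite[Proposition 2.2 and Remark 2.5]{Sb2}}]\label{prop:chart}
A future boundary point of a globally hyperbolic spacetime is the centre of a box chart $(y^0,y)\in(-\varepsilon_0,\varepsilon_0)\times(-\varepsilon_1,\varepsilon_1)^3$ in which the metric is as close as we wish to the Minkowski metric. There is a Lipschitz function $f$ whose graph consists of future boundary points and such that $\mathcal O=\{y^0<f(y)\}$ lies in $\M$, to the future of a given Cauchy hypersurface. A past directed timelike curve in the box which starts in $\mathcal O$ stays in $\mathcal O$.
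\end{proposition}

For $j\in\mathbb N$, let $\Sigma_t^j=\Sigma_t\cap\{|u|\le j\}$. Let $\mathcal A_j(t)$ be the supremum of the areas of the Borel subsets of $\Sigma_t\cap\{u=0\}$ which have diameter at most $2$ in the intrinsic distance of $\Sigma_t^j$.

\begin{proposition}\label{prop:obstruction}
Suppose that a $C^0$-extension of $\M$ has a future boundary point. Then, for $\D$ or for $\iota^*\D$, there is a $j$ with $\liminf_{t\to\infty}\mathcal A_j(t)>0$.
\end{proposition}

\begin{proof}
Take a chart as in Proposition \ref{prop:chart}, with $\mathcal O\subset\{t>t_0\}$. We may assume that future causal vectors lie in the cone $\mathcal C=\{|y|\le2y^0\}$, and that spacelike graphs have slope at most $2$.

The vertical line over $y$ is a future inextendible timelike curve $c_y$ of $\M$. We parametrize it by $t$. It ends at $p(y)=(f(y),y)$. Let $u_\infty(y)$ and $v_\infty(y)$ be the limits of the increasing functions $u$ and $v$ along it. They are lower semicontinuous in $y$, and at least one of them is infinite. After shrinking the box, its bottom is relatively compact in $\M$. Hence $u,v\ge-j_0$ on $\mathcal O$ for some $j_0$. Constants in this proof may depend on $j_0$.

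\emph{Step 1: Angles at infinity.} By Proposition \ref{prop:metric}, $b$ has a limit $b_\infty(u,\theta)$ as $v\to\infty$, and $\|b-b_\infty\|_{C^1}\ls e^{-t}$. Let $\Psi_u$ be the flow of $b_\infty$ with $\Psi_0=\mathrm{id}$, and put $\Theta=\Psi_u^{-1}(\theta)$. In the quadrant $\{u,v\ge-j_0\}$ we have $|u|\le t+j_0$. So the Lipschitz constants of $\Psi_u^{\pm1}$ are $\ls e^{\lambda t}$ there.

Let $\pi_\theta$ be the orthogonal projection of $\R^3$ onto $T_\theta\Sp$. The timelike curves parametrized by $t$ are exactly the solutions of
\begin{equation}\label{control}
\dot\theta=\tfrac12(1-\dot x)\,b+E(\pi_\theta w),\qquad w(t)\in\R^3,\quad \dot x^2+|w|^2<1 .
\end{equation}
We call $(\dot x,w)$ a \emph{control} of the curve. The controls form a convex set. Along every timelike curve in the quadrant,
\begin{equation}\label{Theta}
|\dot\Theta|\ls e^{\lambda t}\big(|b-b_\infty|+|E|\big)\ls e^{-t/2}.
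\end{equation}
Thus $\Theta(c_y(t))$ converges uniformly to a continuous function $\Theta_\infty(y)$.

By \eqref{VC1}, the right side of \eqref{control} has Lipschitz constant at most $1/10$ in $\theta$. Consider two curves in the quadrant with the same control and the same $x(t)$ for $t\le T$. By Gr\"onwall's inequality:
\begin{equation}\label{back}
\text{if their $\Theta$ differ by $O(e^{-T/2})$ at time $T$, their $\theta$ differ by $O(e^{-T/4})$ for }t\le T .
\end{equation}

\emph{Step 2: Comparing boundary points.} We claim that each $y_0$ has a neighbourhood $B$ with the following property. Let $y,y'\in B$ satisfy $\Theta_\infty(y)=\Theta_\infty(y')$. Suppose that points $q_i\in\mathcal O$ converge to $p(y')$, with
\[
\liminf u(q_i)\ge u_\infty(y),\qquad \liminf v(q_i)\ge v_\infty(y).
\]
Then $p(y')-p(y)\in\mathcal C$.

Choose a large $t_a$ and a small open ball $\mathcal N\subset\mathcal O$ around $c_{y_0}(t_a)$. We can arrange that $(\overline{\mathcal N}+\mathcal C)\cap(q-\mathcal C)$ lies in a fixed compact subset of the box for all $q$ near $p(y_0)$. Consider a continuous path of timelike curves in $\M$, each running from a point of $\mathcal N$ to the same such $q\in\mathcal O$. If one of them lies in $\mathcal O$, then all do. Indeed, this condition is open. It is closed because a limit curve stays in the compact set, and hence in $\mathcal O$ by Proposition \ref{prop:chart}.

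Write $q_i=c_{y_i}(t_i)$, so that $y_i\to y'$ and $t_i\to\infty$. Let $T_1>t_a$ be a large time, to be chosen, and let $T\ge T_1$. For large $i$, both $u$ and $v$ are larger at $q_i$ than at $c_y(T)$. We consider two controls on $[t_a,t_i]$. The first is that of $c_{y_i}$. The second is that of $c_y$ up to time $T$, followed by $w=0$ and the constant $\dot x$ which leads from $x(c_y(T))$ to $x(q_i)$. For the vertical lines we take $w$ tangent to $\Sp$.

For $\varrho\in[0,1]$, let $c^\varrho$ be the timelike curve which ends at $q_i$ and whose control is the corresponding convex combination. Then $c^0=c_{y_i}$. The $(u,v)$-components of $c^\varrho$ are convex combinations of those of $c^0$ and $c^1$, so $c^\varrho$ stays in the quadrant.

By \eqref{Theta}, $\Theta(c^\varrho(T_1))$ is within $O(e^{-T_1/2})$ of $\Theta(q_i)$, and hence of $\Theta(c_{y_i}(T_1))$. On $[t_a,T_1]$, the control and the $x$-component of $c^\varrho$ tend to those of $c_{y_0}$ as $B$ shrinks. By \eqref{back} and continuous dependence, $c^\varrho(t_a)$ is within $O(e^{-T_1/4})+o(1)$ of $c_{y_0}(t_a)$, where $o(1)\to0$ as $B$ shrinks. We choose first $T_1$ and then $B$ so that $c^\varrho(t_a)\in\mathcal N$ for all $\varrho$. It follows that $c^1$ lies in $\mathcal O$, and therefore
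\[
q_i-c^1(t)\in\mathcal C\qquad\text{for }t\in[t_a,t_i].
\]

Now $\Theta(q_i)\to\Theta_\infty(y')=\Theta_\infty(y)$. So for large $i$, the values $\Theta(c^1(T))$ and $\Theta(c_y(T))$ differ by $O(e^{-T/2})$. By \eqref{back}, for fixed $t$ the point $c^1(t)$ is within $O(e^{-T/4})$ of $c_y(t)$. Letting $i$, then $T$, then $t$ tend to infinity proves the claim.

\emph{Step 3: An open set of angles.} Let $B$ be a ball as in Step 2. Suppose that $\{u_\infty=v_\infty=\infty\}$ is dense in $B$. Then every $p(y')$ with $y'\in B$ is a limit of points $q_i\in\mathcal O$ with $u(q_i),v(q_i)\to\infty$. If $\Theta_\infty(y)=\Theta_\infty(y')$, Step 2 applies in both directions and gives $y=y'$. So $\Theta_\infty$ is a continuous injection of a $3$-ball into $\Sp$, which is impossible.

Hence some smaller ball is covered by the closed sets $\{u_\infty\le j\}$ and $\{v_\infty\le j\}$, $j\ge j_0$. By Baire's theorem, one of them contains a ball $B'$. Replacing $\D$ by $\iota^*\D$ exchanges $u$ and $v$. So we may assume that $u_\infty\le j$ and $v_\infty=\infty$ on $B'$. After shrinking $B'$, Step 2 applies in it.

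Let $y,y'\in B'$ have the same $\Theta_\infty$, and say $u_\infty(y)\le u_\infty(y')$. Step 2 with $q_i=c_{y'}(i)$ gives $f(y')-f(y)\ge\frac12|y'-y|$. Thus
\[
(\Theta_\infty,f):B'\to\Sp\times\R
\]
is continuous and injective. By invariance of domain its image is open. So $\Theta_\infty(B')$ contains a disc $Z$.

\emph{Step 4: Conclusion.} For large $t$, the part of $\Sigma_t\cap\mathcal O$ over $B'$ is a spacelike graph contained in $\Sigma_t^j$. We may take $B'$ so small that its intrinsic diameter is at most $1$.

Let $Z_t$ be the set $\{\theta\in Z\}$ in $\Sigma_t\cap\{u=0\}$, where $\Theta=\theta$. Its area is bounded below, since $\det\e\approx1$. Given a point of $Z_t$, choose $y\in B'$ such that $\Theta_\infty(y)$ is its angle. Move from the point within $\Sigma_t^j$, at constant $\Theta$, until $u=u(c_y(t))$. This path has length $\ls j(|\Om|+|\e^{-1}||b-b_\infty|)$. Then move within the sphere to $c_y(t)$. By \eqref{Theta}, this path has length $O(e^{-t/2}|\e^{-1}|)$. Both lengths tend to zero uniformly. So $Z_t$ has diameter at most $2$ in $\Sigma_t^j$ for large $t$.
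\end{proof}

\section{Formation of Large Distortion}

\subsection{Joining Solutions of the Constraints}
Let $\Phi$ be the constraint map. The \emph{KIDs} of a vacuum data set are the elements of the kernel of the adjoint of its linearization. They correspond to the Killing fields of the development \cite{Mon}. We use the local deformation theorem of Corvino--Schoen \cite[Section 4]{CS} and Chru\'sciel--Delay \cite[Sections 3 and 5]{CD2} in the following form. See also \cite{CH} for its uniformity in the data.

\begin{proposition}\label{prop:CS}
Let $\mathcal W$ be a bounded connected smooth domain. Let $\D_\infty$ be smooth vacuum data on $\overline{\mathcal W}$, with space of KIDs $\mathscr K$, and let $\zeta\in C_c^\infty(\mathcal W)$ be a nonzero nonnegative function. Suppose that $\D_i\to\D_\infty$ in $C^\infty(\overline{\mathcal W})$, with $\Phi(\D_i)$ supported in a fixed compact subset of $\mathcal W$. Fix $s$. For large $i$ there are smooth corrections $\mathfrak h_i$, vanishing to infinite order at $\partial\mathcal W$, such that
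\[
\mathfrak h_i\to0\ \text{ in }C^s,\qquad \Phi(\D_i+\mathfrak h_i)\in\zeta\mathscr K .
\]
The construction respects any symmetry common to $\mathcal W$, $\zeta$ and the data.
\end{proposition}

\begin{proposition}\label{prop:join}
Fix $s$ and $\ep'>0$. Let $\D_i'$ and $\D_i''$ be vacuum data on $\{|x|\le2\}$ which converge to $\D_\K$ in $C^\infty$. For large $i$ there are smooth vacuum data within $\ep'$ of $\D_\K$ in $C^s$ which equal $\D_i'$ for $x\le-1$ and $\D_i''$ for $x\ge1$.
\end{proposition}

\begin{proof}
We first remove the KIDs by a small perturbation. Take a fixed point of $\iota$ off the axis, and two small geodesic balls $B_1\Subset B_2$ centred there. For $\ell$ near $1$, the data $(\ell^2\bar g_\K,\ell k_\K)$ belong to a Kerr metric of mass $\ell M$. Use an $\iota$-invariant cutoff to pass from these data near $\overline{B_1}$ to $\D_\K$ outside $B_2$, and apply Proposition \ref{prop:CS} on the shell. The resulting value of $\Phi$ is even under $\iota$, while all KIDs of Kerr are odd. So it vanishes; this use of parity follows \cite{CD1}. We obtain vacuum data $\D^\ell\to\D_\K$ in $C^s$ as $\ell\to1$. We may assume that $s$ is large.

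We claim that $\D^\ell$ has no KIDs on $\{|x|<1\}$ for $\ell\ne1$ close to $1$. Otherwise we obtain Killing fields for a sequence $\ell\to1$, which we normalize by their $1$-jets at the centre. By the Killing transport equations, a subsequence converges to a nonzero combination of $\partial_x$ and $\partial_\varphi$. The flow of this limit carries the centre out of $\overline{B_2}$. So for $\ell$ close to $1$, the flow gives a local isometry between Kerr metrics of masses $\ell M$ and $M$.

This is impossible, because the mass is a local invariant. Indeed, $w=M^{-1/3}(r-ia\cos\vartheta)$ is determined by the Weyl tensor, up to conjugation and a cube root of unity, and
\[
g^{-1}(dw,dw)+2\,\mathrm{Re}(1/w)=M^{-2/3}.
\]
The root is fixed by requiring the left side to be real.

Now fix such an $\ell$, with $\D^\ell$ within $\ep'/2$ of $\D_\K$. Let $\psi(x)$ be a cutoff equal to $1$ for $x\le-\frac12$ and to $0$ for $x\ge\frac12$. Apply Proposition \ref{prop:CS} on $\{|x|<1\}$, where $\mathscr K=0$, to the sequence
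\[
\psi\D_i'+(1-\psi)\D_i''+\D^\ell-\D_\K\longrightarrow\D^\ell .\qedhere
\]
\end{proof}

If $\D\in\mathscr V^p$, its far translates converge locally to $\D_\K$, and its tails are small in each $\|\cdot\|_{s,p}$. Joining $\D$ to $\D_\K$ at both ends gives the following.

\begin{corollary}\label{cor:dense}
The data which equal $\D_\K$ outside a compact set are dense in $\mathscr V^p$.
\end{corollary}

\subsection{Stretching Solutions}
From now on $\vartheta$ denotes the polar angle of $\theta$.

\begin{proposition}\label{prop:stretch}
Let $\vartheta_0\in(0,1)$ and $Q\ge1$. There is a $T\ge t_0$ such that the following holds for all small $\kappa>0$. There are vacuum data $\D_\kappa$ on $\Sigma_{t_0}$, independent of $x$, with $\D_\kappa-\D_\K=O(\kappa)$ in every $C^s$. Their development exists in double null gauge up to $t_\kappa=T+Q/\kappa$, and
\[
\int_{t_0}^{t_\kappa}\big(|\hat\chi|+|\hat\chib|\big)\,dt\ls Q .
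\]
At time $t_\kappa$ we have $\det\e\approx1$, and
\[
|d\vartheta|_\gamma\ls e^{-3Q/4}\qquad\text{for }\vartheta_0\le\vartheta\le\pi-\vartheta_0 .
\]
The constants in $\ls$ and $\approx$ do not depend on $\vartheta_0$, $Q$ or $\kappa$.
\end{proposition}

\begin{proof}
Let $0\le m(\vartheta)\le1$ be smooth, equal to $1$ on $[\vartheta_0,\pi-\vartheta_0]$ and to $0$ near the poles.

\emph{Step 1: Data on a late slice.} On the Kerr slice $\Sigma_T$ take the orthonormal frame $f_0,f_1,f_2$, where $f_0$ is normal to the spheres and $f_2=\partial_\varphi/|\partial_\varphi|$. Composing $\iota$ with the Killing flows, we get for each point an isometry which fixes it. This isometry preserves $f_1$, reverses $f_0$ and $f_2$, and exchanges $L$ and $\Lb$.

We keep the metric, and change only the diagonal entries of $\mathsf k=\Om k$, by functions of $\vartheta$. The momentum constraints along $f_0$ and $f_2$ then hold by symmetry. Put
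\[
H=\mathsf k_{11}+\mathsf k_{22},\qquad d=\tfrac12(\mathsf k_{11}-\mathsf k_{22}),\qquad W=\mathsf k_{00}+\tfrac12H .
\]
With $k=\frac12\mathcal L_ng$, where $n$ is the future unit normal, we have $W_\K+1,\,H_\K,\,d_\K=O(e^{-2T})$. The remaining two constraints are
\begin{gather*}
WH-\tfrac14H^2-d^2=W_\K H_\K-\tfrac14H_\K^2-d_\K^2,\\
f_1(\check W-\check d)=(f_1\log\Om)\,\check H+2(f_1\log|\partial_\varphi|)\,\check d .
\end{gather*}
We prescribe $\check d=\kappa m$. The first equation determines $\check H$ as a smooth function of $\check W$, $\kappa$ and $\vartheta$. The second is then a regular ordinary differential equation for $\check W$. We solve it with $\check W=0$ near the north pole. Near the south pole its right side is odd in the arclength from the pole, so $\check W$ is even and the data are smooth.

This gives $\check W,\check H=O(\kappa)$ in every $C^s$, \emph{uniformly in $T$}. Hence the envelope of these data on $\Sigma_T$ is a constant $A\le C_m\kappa$, where $C_m$ depends on $m$ but not on $T$. At time $T$ we have
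\[
\xi=\xi_0:=\kappa m\,(f_1\otimes f_1-f_2\otimes f_2).
\]

\emph{Step 2: Forward evolution.} For small $\kappa$, Proposition \ref{prop:main} applies with initial time $T$ and $I=[-Q/\kappa,Q/\kappa]$, because $\|A\|_{L^2(I)}\ls C_m\sqrt{Q\kappa}$. By translation invariance, the solution exists for all $x$ up to time $t_\kappa$.

The solution inherits the symmetries of the data. In particular $L\vartheta=\Lb\vartheta=0$. If $f_1,f_2$ and $\xi_0$ are now defined using the evolving metric, then also $\chib(f_1,f_2)=-\chi(f_1,f_2)$. Since $[\Lb,\partial_\varphi]=0$, the frame rotates along $\Lb$ at the rate $\chib(f_1,f_2)$. As $\xi_0(f_1,f_2)=0$, it follows that
\[
|\Db\xi_0|\ls\kappa\big(e^{-2t}+|\xi-\xi_0|\big).
\]
Here $J\ls C_mQ$. So for small $\kappa$, Proposition \ref{prop:ricci} gives $|\xi|+|\xib|\ls A$. By \eqref{diff1} and Proposition \ref{prop:h}, we get $|\Db\xi|\ls Ae^{-t/2}+A^3$. Gr\"onwall's inequality now yields
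\[
|\xi-\xi_0|\ls e^{CQ}\big(C_m\kappa e^{-T/2}+C_m^3Q\kappa^2\big)\le\kappa/4\qquad\text{for }T\le t\le t_\kappa,
\]
provided we choose first $T$ large and then $\kappa$ small.

This proves the integral bound on $[T,t_\kappa]$. Where $m=1$, it also gives
\[
L\log|d\vartheta|_\gamma=-\chi(f_1,f_1)\le-\tfrac34\kappa+|h|+Ce^{-2t}.
\]
Integrating from $T$ to $t_\kappa$ proves the bound on $d\vartheta$.

\emph{Step 3: Backward evolution.} With $T$ fixed, solve back to time $t_0$. This is a finite-time perturbation of Kerr which depends smoothly on $\kappa$. For small $\kappa$ the double null foliation persists. The solution is independent of $x$ and is $O(\kappa)$-close to Kerr in every $C^s$. Let $\D_\kappa$ be its data on $\Sigma_{t_0}$. The interval $[t_0,T]$ contributes $\ls1$ to the integral when $\kappa$ is small.
\end{proof}

\subsection{Inserting a Wave Train}

\begin{proposition}\label{prop:insert}
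Let $1<p\le2$ and $j,n\in\mathbb N$. A dense set of data in $\mathscr V^p$ has the following property for all large $t$. Every Borel subset of $\Sigma_t\cap\{u=0\}$ of diameter at most $3$ in $\Sigma_t^j$ has area at most $1/(2n)$.
\end{proposition}

\begin{proof}
\emph{Step 1: The data.} By Corollary \ref{cor:dense}, it suffices to approximate data $\D$ which equal $\D_\K$ outside a compact set. Choose $x_1>t_0+2j$ such that $\D=\D_\K$ for $x\ge x_1-4$. Let $\vartheta_0$ and $Q$ be constants to be chosen, and put $x_2=x_1+2(t_\kappa-t_0)$.

The new data are $\D$ for $x\le x_1-2$, then $\D_\kappa$ on $[x_1,x_2]$, and $\D_\K$ for $x\ge x_2+2$. We fill the two gaps by Proposition \ref{prop:join}. For any fixed $s\ge N+6$, their distance from $\D$ in $\|\cdot\|_{s,p}$ is $O(\ep')+O(\kappa^{1-1/p})$. Since $p>1$, we can make this as small as we wish. In particular the new data lie in $\mathscr V^p$.

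For $i=1,2$, let $(u_i,v_i)$ be the coordinates of the sphere $\{x=x_i\}$ in $\Sigma_{t_0}$. Then $u_2<u_1<-j$ and $v_1<v_2$. On $\Delta([x_1,x_2])$ the solution is that of Proposition \ref{prop:stretch}. The apex of this triangle is the stretched sphere $S_{u_1,v_2}$. We must show that the later evolution does not undo the stretching.

\emph{Step 2: The shear after the apex.} Consider a rectangle in $\{t\ge t_0\}$ with past corner $(u',v')$. Put
\[
X=\int\sup_u|\xi|\,dv,\qquad \Xb=\int\sup_v|\xib|\,du .
\]
Let $X_0$ and $\Xb_0$ be the integrals of $|\xi|$ on the side $u=u'$ and of $|\xib|$ on the side $v=v'$. By \eqref{shear}, we have $X\ls1+X_0+\ep^2\Xb$, and its conjugate. For bounded rectangles, and then by exhaustion for all, this gives
\begin{equation}\label{rect}
X\ls1+X_0+\ep^2\Xb_0,\qquad \Xb\ls1+\Xb_0+\ep^2X_0 .
\end{equation}

Apply \eqref{rect} to $[u_1,\infty)\times[v_1,v_2]$. By Proposition \ref{prop:stretch}, $X_0\ls Q$. The side $v=v_1$ lies in $\Delta((-\infty,x_1])$. The envelope for that interval has $L^1$ norm bounded by a constant $C_\D$ independent of $Q$ and $\kappa$. So $\Xb_0\ls C_\D$ by Proposition \ref{prop:ricci}. Therefore
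\[
\int_{u_1}^\infty|\xib|(u,v_2)\,du\ls C_\D+\ep^2Q .
\]
In the same way, the rectangle $[u_2,u_1]\times[v_2,\infty)$ gives this bound for $\int_{v_2}^\infty|\xi|(u_1,v)\,dv$. A third application of \eqref{rect} then yields
\begin{equation}\label{after}
X+\Xb\ls C_\D+\ep^2Q\qquad\text{on }[u_1,\infty)\times[v_2,\infty).
\end{equation}

\emph{Step 3: Projection to the apex.} For large $t$, define
\[
\Pi:\Sigma_t\cap\{u_1\le u\le j\}\to S_{u_1,v_2}
\]
by flowing along $L-\Lb$ until $u=u_1$, and then backwards along $L$. The first flow is orthogonal to the spheres. The two flows change $\gamma$ at the rates $2(\chi-\chib)$ and $2\chi$. By Proposition \ref{prop:h}, the integrals of the traces along them are $\ls1$ for large $t$. So on each sphere $\Pi$ changes areas by a bounded factor. By \eqref{after}, the Lipschitz constant of $\Pi$ is at most $\exp(C(C_\D+\ep^2Q))$. Since $t_*$ is large, $C\ep^2\le\frac14$.

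Let $Z\subset\Sigma_t\cap\{u=0\}$ have diameter at most $3$ in $\Sigma_t^j$. Let $\tilde\vartheta$ be the function $\vartheta$ truncated to the range $[\vartheta_0,\pi-\vartheta_0]$. By Proposition \ref{prop:stretch}, its oscillation on $\Pi(Z)$ is $\ls e^{CC_\D-Q/2}$. This is at most $\vartheta_0$ if $Q$ is large. Then $\Pi(Z)$ lies in a band of polar angles of width $2\vartheta_0$. Hence $\mathrm{Area}(Z)\ls\vartheta_0$. We conclude by choosing first $\vartheta_0$, then $Q$, and then $\ep'$ and $\kappa$.
\end{proof}

\section{Genericity and a Change of Initial Hypersurface}\label{sec:final}

Call a data set \emph{future inextendible} if no $C^0$-extension of its maximal development has a future boundary point.

\begin{proposition}\label{prop:generic}
For $1<p\le2$, the future inextendible data contain a dense $G_\delta$ subset of $\mathscr V^p$.
\end{proposition}

\begin{proof}
Let $\mathscr G_{j,n}$ be the interior of the set of data for which $\mathcal A_j(t)\le1/n$ at some $t\ge n$. For fixed $t$, the metric on the compact set $\Sigma_t^j$ depends continuously on the data, by Cauchy stability. So $\mathscr G_{j,n}$ contains the data of Proposition \ref{prop:insert}, and it is dense.

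For data in $\mathscr G=\bigcap_{j,n}\mathscr G_{j,n}$, we have $\liminf_{t\to\infty}\mathcal A_j(t)=0$ for every $j$. By Proposition \ref{prop:obstruction}, all data in $\mathscr G\cap\iota^*\mathscr G$ are future inextendible.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
The Kerr slab between $\Sigma$ and $\Sigma_{t_0}$ is compact modulo translations in $\tau$. On it we impose the wave map gauge relative to the Kerr metric. Cauchy data for the reduced equations which satisfy the constraints and the gauge condition are equivalent to pairs $(\D,\mathcal S)$. Here $\D$ is a vacuum data set and $\mathcal S$ is a freely chosen lapse and shift. We measure $\mathcal S-\mathcal S_\K$ in the norms \eqref{norm} too.

By finite speed of propagation and the standard energy estimates, the reduced equations can be solved across the slab, in either direction, when one norm $\|\cdot\|_{s,2}$ of high order is small. The two evolution maps are continuous for the family of norms $\|\cdot\|_{s,p}$, and they are inverse to each other. Choose $s_0$ large, $\ep_0$ small, and a small neighbourhood $\mathscr S$ of $\mathcal S_\K$. Then forward evolution is a homeomorphism from $\mathscr U^p\times\mathscr S$ onto an open set of pairs on $\Sigma_{t_0}$ whose first component lies in $\mathscr V^p$. Corresponding data have the same maximal development, in which both slices are Cauchy hypersurfaces.

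Theorem \ref{thm1} now follows from Corollary \ref{cor:global}.

Let $1<p\le2$, and let $\mathscr I\subset\mathscr U^p$ be the set of future inextendible data. By Proposition \ref{prop:generic}, $\mathscr I\times\mathscr S$ is comeagre in $\mathscr U^p\times\mathscr S$. A comeagre subset of a product of Polish spaces has a comeagre section, by the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Kec}. Hence $\mathscr I$ is comeagre in $\mathscr U^p$.

Finally, reverse the time orientation. The set $\{r=r_+\}$ is also a bifurcate Killing horizon whose branches are exchanged by $\iota$. So Lemma \ref{lem:kerr} holds near it, and all later arguments apply unchanged. After decreasing $\ep_0$, the past inextendible data are therefore comeagre as well. Every $C^0$-extension has a future or a past boundary point, and Theorem \ref{thm2} follows.
\end{proof}

\end{document}
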